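\documentclass{amsart}

\usepackage{amsmath,amssymb,amsfonts}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{enumerate}
\usepackage[pdfborder={0 0 0}]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{quest}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rems}[thm]{Remarks}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\km}{\mathfrak m}
\newcommand{\kS}{\mathfrak S}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Proj}{\mathrm{Proj}}
\newcommand{\Frac}{\mathrm{Frac}}
\newcommand{\Gal}{\mathrm{Gal}}

\begin{document}

\title[]{On the number of squares in the analytic Hilbert's 17th problem}
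\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a nonnegative real-analytic function on a compact manifold of dimension $n$ is a sum of $5n+2$ squares of meromorphic functions, and that the Pythagoras number of $\R((x_1,\dots,x_n))$ is at most $5n+2$. The previous bounds were $2^n$ and $2^{n-1}$. Since $n$ squares may be needed, this determines the order of growth in both problems. We also obtain a linear bound on Stein compacta endowed with an antiholomorphic involution.
\end{abstract}
\maketitle

\section*{Introduction}

\subsection{Pythagoras numbers in analytic geometry}
\label{parhistory}

The \textit{Pythagoras number} $p(F)$ of a field $F$ is the smallest integer $N$ (or $+\infty$) such that all sums of squares in $F$ are sums of $N$ squares. Artin \cite{Artin} solved Hilbert's 17th problem by proving that a nonnegative real polynomial in $n$ variables is a sum of squares of rational functions, and Pfister \cite{Pfister} showed that $2^n$ squares are enough. This article deals with the corresponding quantitative problem for fields of analytic origin. These have infinite transcendence degree, so results on algebraic function fields do not apply to them. Let us first recall the existing bounds.

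\subsubsection{Compact manifolds}
\label{parcompact}

Let $M$ be a connected compact real-analytic manifold of dimension $n\geq 1$. Its field $\cM(M)$ of meromorphic functions is the fraction field of its ring of real-analytic functions. Ruiz \cite[Theorem~1]{Ruiz} and Jaworski \cite[Theorem~1]{Jaworski} proved that a nonnegative real-analytic function on $M$ is a sum of squares in $\cM(M)$. Their arguments give no bound on the number of squares. The first bound valid in all dimensions, namely $p(\cM(M))\leq 2^n$, is due to Benoist \cite[Theorem~0.1]{Compacta}.

\subsubsection{Power series}

The local version of the problem concerns the fraction field $\R((x_1,\dots,x_n))$ of $\R[[x_1,\dots,x_n]]$. Choi, Dai, Lam and Reznick \cite{CDLR} computed that its Pythagoras number is $2$ when $n=2$, and raised the problem of bounding it in general. Hu \cite{Hu} settled the case $n=3$, and Benoist \cite{Henselian} proved that $p(\R((x_1,\dots,x_n)))\leq 2^{n-1}$ for all $n$, as part of a theorem on Henselian local domains.

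\subsection{Linear bounds}

The bounds of \cite{Henselian, Compacta} are deduced from the vanishing of Galois cohomology classes of degree about $n$. Such a class governs a Pfister form of dimension about $2^n$, which is why these bounds are exponential. In the other direction, a theorem of Cassels implies that both Pythagoras numbers are at least $n$ (see Proposition \ref{proplower}). This leaves a wide gap.

\begin{quest}
\label{quest}
How fast do $p(\cM(M))$ and $p(\R((x_1,\dots,x_n)))$ grow with $n$? In particular, are the bounds $2^n$ and $2^{n-1}$ optimal?
\end{quest}

We prove that the growth is linear.

\begin{thm}[Corollary \ref{corM} and Proposition \ref{proplower}]
\label{th1}
Let $M$ be a connected compact real-analytic manifold of dimension $n\geq 1$. Every nonnegative real-analytic function on $M$ is a sum of $5n+2$ squares in $\cM(M)$, and
$$n\leq p(\cM(M))\leq 5n+2.$$
\end{thm}

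\begin{thm}[Theorem \ref{thlocal}]
\label{th2}
Let $A$ be a Henselian Noetherian local domain of dimension $n\geq 1$, with fraction field $F$ and residue field $k$. Then $p(F)\leq 5n+2$ if $k$ is real closed, and $p(F)\leq 5n+4$ if $k$ is a number field.
\end{thm}

Theorem \ref{th2} applies to formal and to convergent power series. Thus $2^n$ is not optimal as soon as $n\geq 5$, and $2^{n-1}$ is not optimal as soon as $n\geq 7$. We do not determine the exact values of these Pythagoras numbers.

\subsection{Stein compacta}

Let $\sigma$ be the generator of $G:=\Gal(\C/\R)$. A \textit{$G$-equivariant Stein space} is a Stein space $S$ on which $\sigma$ acts by an antiholomorphic involution. A compact subset $K\subset S$ is \textit{Stein} if it has a basis of Stein open neighborhoods. If $S$ is normal, $K$ is $G$-invariant and $K/G$ is connected, then the ring $\cO(K)^G$ of germs of $G$-equivariant holomorphic functions along $K$ is a domain. We let $\cM(K)^G$ be its fraction field. This is the setting of \cite{Compacta}, where exponential bounds are obtained for these fields as well.

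\begin{thm}[Theorem \ref{thStein}]
\label{th3}
Let $S$ be a normal $G$-equivariant Stein space of dimension $n\geq 1$. Let $K\subset S$ be a $G$-invariant Stein compact subset with $K/G$ connected. Then $p(\cM(K)^G)\leq 13n+8$. If $K\subset S^G$, then $p(\cM(K)^G)\leq 5n+2$.
\end{thm}

Our proofs use no cohomology. They reduce the study of arbitrary sums of squares to that of \textit{strictly} positive functions, which are squares in the real-analytic case. The reduction has two steps.

First, we show that multiplying the underlying space by a circle costs only two squares (Theorem \ref{thcircle}). A positive real polynomial has many factorizations $P=cz\bar z$. As in the classical theory of Fej\'er, Riesz and Szeg\H{o}, one of them is singled out by an extremal property. We detect it by the sign of a function, in the spirit of Mah\'e's separation of connected components by signatures \cite{Mahe}, and we descend to the ground field with Scharlau's norm principle.

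Second, we write any sum of squares as the product of a short sum of squares and of a value of a strictly positive function on a torus of relative dimension $2n$ (Proposition \ref{propsmall}). This is a general position argument.

In Theorem \ref{th3}, functions that are positive on $K^G$ need not be squares. To handle them, we use a polynomial convexity theorem of Smirnov and Chirka \cite{SC}, in the form recorded by Benoist in \cite[Lemma 2.3]{Vanishing}.

\section{Positive functions on tori}

This section leads up to Theorem \ref{thcircle}. All fields have characteristic $0$. We let $\Sigma_N(F)$ be the set of sums of $N$ squares in a field $F$, and $\langle a_1,\dots,a_N\rangle$ be the quadratic form $\sum a_jy_j^2$. Recall that a nondegenerate isotropic form represents all elements of $F$. In particular, if $-1\in\Sigma_N(F)$, then $F=\Sigma_{N+1}(F)$.

\subsection{Products and specializations}

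The next two lemmas are due to Pfister and to Cassels and Pfister. We recall their short proofs.

\begin{lem}
\label{lemprod}
Let $F$ be a field and fix $r,s\geq 1$.
\begin{enumerate}[(i)]
\item If $s$ is even, then $\Sigma_2(F)\cdot\Sigma_s(F)\subset\Sigma_s(F)$.
\item One has $\Sigma_r(F)\cdot\Sigma_s(F)\subset\Sigma_{r+s-1}(F)$.
\end{enumerate}
\end{lem}

\begin{proof}
The sets $\Sigma_{2^e}(F)$ are stable under multiplication (see \cite[X, \S 1]{Lam}). The case $e=1$ gives (i). We prove (ii) by induction on $r+s$, assuming that $r\leq s$. Let $2^e$ be the smallest power of $2$ with $2^e\geq r$. If $s\leq 2^e$, we are done because $2^e\leq 2r-1\leq r+s-1$. If $s>2^e$, write $\Sigma_s(F)=\Sigma_{2^e}(F)+\Sigma_{s-2^e}(F)$. By induction, the product lies in $\Sigma_{2^e}(F)+\Sigma_{r+s-2^e-1}(F)$.
\end{proof}

\begin{lem}
\label{lemspec}
Let $F$ be a field, let $x=(x_1,\dots,x_e)$ be indeterminates, and fix $a\in F^e$.
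\begin{enumerate}[(i)]
\item If a quadratic form with coefficients in $F[x]$ has a nontrivial zero over $F(x)$, then its specialization at $a$ has a nontrivial zero over $F$.
\item If $Q\in F[x]$ belongs to $\Sigma_N(F(x))$, then $Q(a)\in\Sigma_N(F)$.
\end{enumerate}
\end{lem}

\begin{proof}
To prove (i), substitute the variables one at a time. When $e=1$, it suffices to evaluate at $a$ a zero whose coordinates are coprime polynomials. Now apply (i) to $\langle 1,\dots,1,-Q\rangle$. Either $Q(a)\in\Sigma_N(F)$, or the form $\langle 1,\dots,1\rangle$ is isotropic and represents $Q(a)$ anyway. This proves (ii).
\end{proof}

\subsection{The factorizations of a polynomial}

Fix $d\geq 1$ and let $i$ be a square root of $-1$. Let $c,r_1,\dots,r_{2d}$ be indeterminates, and write
$$P(t)=c\prod_{j=1}^{2d}(t-r_j)=\sum_{j=0}^{2d}c_jt^j.$$
Letting $I$ run over the subsets of $\{1,\dots,2d\}$ of cardinality $d$, define
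\begin{equation}
\label{defchi}
\mu_I:=c\prod_{j\in I}(i-r_j)\prod_{j\notin I}(-i-r_j)\quad\textrm{and}\quad\chi_P(s):=\prod_I(s-\mu_I).
\end{equation}
The group $\kS_{2d}\times G$ acts on $\Omega:=\Q(i)(c,r_1,\dots,r_{2d})$, the first factor permuting the $r_j$ and the second acting on $i$ only. It permutes the $\mu_I$, and $\sigma$ replaces $I$ with its complement. The coefficient of $\chi_P$ that has degree $e$ in the $\mu_I$ is therefore $c^e$ times a symmetric polynomial in the $r_j$ with rational coefficients, of degree $\leq e$ in each $r_j$. Such a polynomial has total degree $\leq e$ in the $c_j/c$. Hence
$$\chi_P\in\Q[c_0,\dots,c_{2d}][s].$$
By specialization, this defines $\chi_P\in A[s]$ for any $\Q$-algebra $A$ and any $P\in A[t]$ of degree $2d$.

\begin{prop}
\label{propchi}
Let $F$ be a field and let $P\in F[t]$ have degree $2d$. Choose $\nu\in F$ such that $g:=-\chi_P(\nu^2)$ is nonzero. Then $P\in\Sigma_2(F(t))+g\cdot\Sigma_2(F(t))$.
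\end{prop}

\begin{proof}
We claim that $\langle 1,1,-P,-P,g\rangle$ is isotropic over $F(t)$. By Lemma \ref{lemspec}~(i), it is enough to check this over $k(t,\nu)$, where $k:=\Q(c_0,\dots,c_{2d})$, where $P$ is the generic polynomial above, and where $\nu$ is an indeterminate.

The field $k$ is the fixed field of $\kS_{2d}\times G$ in $\Omega$. This group acts transitively on the subsets $I$. Let $H$ be the stabilizer of $I_0:=\{1,\dots,d\}$ and set $k':=\Omega^H$. Then $\mu:=\mu_{I_0}$ belongs to $k'$, and $\chi_P$ is its characteristic polynomial over $k$.

The group $H$ is generated by $\kS_d\times\kS_d$ and by $\tau\sigma$, where $\tau$ is a permutation exchanging $I_0$ and its complement. So $k'(i)$ is the fixed field of $\kS_d\times\kS_d$. It has degree $2$ over $k'$, and its nontrivial automorphism $a\mapsto\bar a$ is induced by $\tau\sigma$. The polynomial $z(t):=\prod_{j\in I_0}(t-r_j)$ has coefficients in $k'(i)$ and satisfies
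$$P=c\,z\,\bar z\quad\textrm{and}\quad\mu=c\,z(i)\,\overline{z(i)}.$$
It follows that $\mu=P\,y\,\bar y$ with $y:=z(i)/z(t)\in k'(i)(t)$. As $y\bar y\in\Sigma_2(k'(t))$, the Pfister form $\varphi:=\langle 1,1,-P,-P\rangle$ represents $\nu^2-\mu$ over $k'(t,\nu)$.

The nonzero values of a Pfister form are exactly its similarity factors \cite[X, Theorem 1.8]{Lam}. By Scharlau's norm principle \cite[VII, Theorem 4.3]{Lam}, the norm of a similarity factor over a finite extension is a similarity factor. The norm of $\nu^2-\mu$ being $\chi_P(\nu^2)=-g$, the form $\varphi$ represents $-g$ over $k(t,\nu)$. This proves the claim.

We thus have a nontrivial relation $P(v_1^2+v_2^2)=w_1^2+w_2^2+gw_3^2$ in $F(t)$. If $v_1^2+v_2^2\neq 0$, divide by it and use Lemma \ref{lemprod} (i). Otherwise, one of the forms $\langle 1,1\rangle$ and $\langle 1,1,g\rangle$ is isotropic, and $\langle 1,1,g,g\rangle$ represents $P$.
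\end{proof}

The following lemma will let us choose $\nu$ so that $g$ is positive.

\begin{lem}
\label{lemroot}
Let $P\in\R[t]$ have degree $2d$ and be positive on $\R$. Let $\lambda\geq\lambda'$ be the two largest moduli of complex roots of $\chi_P$, counted with multiplicity. Then $\lambda>\lambda'$, and $\chi_P(s)<0$ for $\lambda'<s<\lambda$.
\end{lem}

\begin{proof}
The leading coefficient $c$ of $P$ is positive, and its roots $r_j$ form $d$ pairs of nonreal conjugate numbers. Let $I_0$ index the roots with negative imaginary part. Then $|i-r_j|>|-i-r_j|$ if $j\in I_0$, and the opposite strict inequality holds if $j\notin I_0$. By (\ref{defchi}), one has $|\mu_I|<|\mu_{I_0}|$ for all $I\neq I_0$. In addition, $\mu_{I_0}=c\prod_{j\in I_0}|i-r_j|^2$ is a positive real number, and hence equals $\lambda$. So $\chi_P(s)/(s-\lambda)$ is a monic real polynomial whose roots have modulus $\leq\lambda'<\lambda$. It is positive for $s>\lambda'$.
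\end{proof}

\subsection{Adding a circle}

If $A$ is a $\Q$-algebra, let $X(A)$ be the set of ring morphisms $A\to\R$, with the topology of pointwise convergence. We view the elements of $A$ as continuous functions on $X(A)$. A \textit{compact domain} is a $\Q$-algebra $A$ that is a domain and such that $X(A)$ is compact. The image of $A$ is then dense in the algebra of continuous functions on $X(A)$, by the Stone--Weierstrass theorem.

For such a ring, let $q(A)$ be the smallest \textit{even} integer $q\geq 2$ (or $+\infty$) such that every element of $A$ that is positive on $X(A)$ belongs to $\Sigma_q(\Frac(A))$.

Let $A\langle t\rangle$ be the ring of fractions $P/(1+t^2)^d$, where $d\geq 1$ and $P\in A[t]$ has degree $\leq 2d$. Its spectrum is the complement of $\{1+t^2=0\}$ in $\PP^1_A$. Consequently, $X(A\langle t\rangle)=X(A)\times\PP^1(\R)$, and $A\langle t\rangle$ is a compact domain with fraction field $\Frac(A)(t)$. We define $A\langle t_1,\dots,t_m\rangle$ by iteration.

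\begin{thm}
\label{thcircle}
If $A$ is a compact domain, then $q(A\langle t\rangle)\leq q(A)+2$.
\end{thm}

\begin{proof}
Set $F:=\Frac(A)$ and assume that $q:=q(A)$ is finite. If $X(A)$ is empty, then $-1\in\Sigma_q(F)$ and $F(t)=\Sigma_{q+1}(F(t))$. Suppose now that $X(A)$ is not empty.

Let $P/(1+t^2)^d$ be positive on $X(A)\times\PP^1(\R)$. For $x\in X(A)$, the image $P_x\in\R[t]$ of $P$ is positive on $\R$, and it has degree $2d$ by positivity at $t=\infty$. Lemma \ref{lemroot} associates with it two numbers $\lambda(x)>\lambda'(x)\geq 0$, which depend continuously on $x$. By the Stone--Weierstrass theorem, there exists $\nu\in A$ such that
$$\sqrt{\lambda'(x)}<\nu(x)<\sqrt{\lambda(x)}\quad\textrm{for all }x\in X(A).$$
The element $g:=-\chi_P(\nu^2)$ of $A$ is then positive on $X(A)$, so $g\in\Sigma_q(F)$. Proposition~\ref{propchi} and Lemma \ref{lemprod} (i) show that $P\in\Sigma_{q+2}(F(t))$. The same holds for $P/(1+t^2)^d$, by Lemma \ref{lemprod} (i) again.
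\end{proof}

\begin{cor}
\label{cortorus}
Fix $m\geq 1$. If $A$ is a compact domain, then $q(A\langle t_1,\dots,t_m\rangle)$ is at most $q(A)+2m$. Moreover $q(\R\langle t_1,\dots,t_m\rangle)\leq 2m$.
\end{cor}

\begin{proof}
Apply Theorem \ref{thcircle} repeatedly. For the second assertion, start from $\R\langle t_1\rangle$: a positive real polynomial in one variable is a sum of two squares.
\end{proof}

\section{From positive functions to sums of squares}

We now bound $p(\Frac(A))$ in terms of $q(A)$ and of the dimension of $A$ (see Theorem \ref{thmain}).

\subsection{General position}

Fix $n\geq 1$. Let $\Delta$ be the diagonal of $\PP^m_\Q\times\PP^m_\Q$. We say that a subset $Y\subset\PP^m(\C)$ is \textit{$n$-small} if there exist Noetherian schemes $Z$ and $W$ with $\dim(Z)\leq n$ and $\dim(W)\leq 2n-2$, and morphisms
$$Z\to\PP^m_\Q\quad\textrm{and}\quad W\to(\PP^m_\Q\times\PP^m_\Q)\setminus\Delta,$$
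such that every $y\in Y$ lifts to $Z(\C)$, and such that $(y,\bar y)$ lifts to $W(\C)$ for every nonreal $y\in Y$.

\begin{lem}
\label{lemgp}
Let $Y\subset\PP^m(\C)$ be $n$-small. Let $F$ be a field and let $h\in F^{m+1}$ be nonzero. There exist linear forms $(\ell_j)_{0\leq j\leq n}$ and $(a_j,b_j)_{1\leq j\leq 2n-1}$ with rational coefficients, none of which vanishes at $h$, such that:
\begin{enumerate}[(i)]
\item the $\ell_j$ have no common zero on $Y$;
\item if $y\in Y$ satisfies $a_j(y)b_j(\bar y)=b_j(y)a_j(\bar y)$ for all $j$, then $y$ is real.
\end{enumerate}
\end{lem}

\begin{proof}
Finitely many nonzero polynomials in the same variables, with coefficients in fields of characteristic $0$, are simultaneously nonzero at some rational point.

Let $(y,y')$ be the image of a point of $W$, viewed over its residue field. As $y\neq y'$, the expression $a(y)b(y')-b(y)a(y')$ is a nonzero polynomial in the coefficients of the linear forms $a$ and $b$. So are $a(h)$ and $b(h)$. We can therefore choose the pairs $(a_j,b_j)$ inductively, in such a way that the $j$-th equation $a_j(y)b_j(y')=b_j(y)a_j(y')$ fails at all the generic points of the closed subset of $W$ defined by the previous ones. Each equation lowers the dimension of this subset, until it is empty. This happens after at most $2n-1$ steps, which gives (ii). The same argument, applied to $Z$ and to the equations $\ell_j(y)=0$, gives (i).
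\end{proof}

\subsection{Reduction to a torus}

Let $A$ be a compact domain with fraction field $F$, and let $h=(h_0,\dots,h_m)\in A^{m+1}$ be nonzero. Let $T\subset\PP^m_A$ be the closure of the $F$-point $[h]$. It is defined by the homogeneous polynomials over $A$ that vanish at $h$. For $x\in X(A)$, its fiber $T_x$ is a closed subscheme of $\PP^m_\R$. We set
$$Y_A(h):=\bigcup_{x\in X(A)}T_x(\C)\subset\PP^m(\C).$$

\begin{prop}
\label{propsmall}
If $Y_A(h)$ is $n$-small and $q:=q(A)$ is finite, then $f:=h_0^2+\dots+h_m^2$ belongs to $\Sigma_{5n+q}(F)$.
\end{prop}

\begin{proof}
We may assume that $-1\notin\Sigma_n(F)$, as otherwise $F=\Sigma_{n+1}(F)$. Choose linear forms as in Lemma \ref{lemgp}. Then $e:=\sum_{j=0}^n\ell_j(h)^2$ is nonzero. Consider the following elements of $F$:
$$\tau_0:=f/e\quad\textrm{and}\quad\tau_j:=a_j(h)/b_j(h)\ \textrm{ for }1\leq j\leq 2n-1.$$
Set $B:=A\langle t_0,\dots,t_{2n-1}\rangle$. Since $1+\tau_j^2\neq 0$, substituting $\tau_j$ for $t_j$ defines a morphism of $A$-algebras $\varepsilon:B\to F$.

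We claim that $\psi:=t_0/(1+t_0^2)\in B$ is positive at every $\xi\in X(B)$ that vanishes on $\ker(\varepsilon)$. Such a $\xi$ consists of a point $x\in X(A)$ and of values $t_j=[\alpha_j:\beta_j]$ in $\PP^1(\R)$. Let $\Gamma\subset\PP^m_B$ be the closure of the $F$-point given by $\varepsilon$ and $[h]$. The image of $\Gamma$ in $\Spec(B)$ is closed and contains $\ker(\varepsilon)$, so it contains $\ker(\xi)$. The fiber $\Gamma_\xi\subset\PP^m_\R$ is therefore nonempty. Let $y$ be one of its complex points. Every homogeneous equation satisfied by $h$ and the $\tau_j$ holds on $\Gamma$. It follows that $y\in T_x(\C)$, and that
\begin{align}
\label{eq1}\beta_j\,a_j(y)&=\alpha_j\,b_j(y)\quad\textrm{for }1\leq j\leq 2n-1,\\
\label{eq2}\beta_0\,(y_0^2+\dots+y_m^2)&=\alpha_0\,(\ell_0(y)^2+\dots+\ell_n(y)^2).
\end{align}
As the $\alpha_j$ and $\beta_j$ are real, (\ref{eq1}) also holds for $\bar y$. So $a_j(y)b_j(\bar y)=b_j(y)a_j(\bar y)$ for all $j$, and $y$ is real by Lemma \ref{lemgp} (ii). Choose real coordinates for $y$. By Lemma~\ref{lemgp}~(i), both sums of squares in (\ref{eq2}) are positive. Hence $\alpha_0\beta_0>0$, which proves the claim.

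By the claim and by compactness, there exist $H_1,\dots,H_r\in\ker(\varepsilon)$ with no common zero on the subset $\{\psi\leq 0\}$ of $X(B)$. If $C$ is a large integer, the element
$$u:=\psi+C(H_1^2+\dots+H_r^2)$$
of $B$ is then positive on $X(B)$. Corollary \ref{cortorus} shows that $u$ is a sum of $4n+q$ squares in $F(t_0,\dots,t_{2n-1})$.

Multiply $u$ by an even power of $\prod_j(1+t_j^2)$ so as to make it a polynomial, and apply Lemma \ref{lemspec} (ii). We find that $\varepsilon(u)=\tau_0/(1+\tau_0^2)$ lies in $\Sigma_{4n+q}(F)$. So does $\tau_0$, by Lemma \ref{lemprod} (i). Since $e\in\Sigma_{n+1}(F)$, Lemma \ref{lemprod} (ii) gives $f=e\tau_0\in\Sigma_{5n+q}(F)$.
\end{proof}

\subsection{Noetherian rings}

\begin{lem}
\label{lemdim}
Let $A$ be a Noetherian domain of dimension $\leq n$, with $n\geq 1$. Let $h\in A^{m+1}$ be nonzero and let $T\subset\PP^m_A$ be the closure of $[h]$. Then $\dim(T)\leq n$, the fibers of $T\to\Spec(A)$ have dimension $\leq n-1$, and the complement $W$ of the diagonal in $T\times_AT$ has dimension $\leq 2n-2$.
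\end{lem}

\begin{proof}
The scheme $T$ is integral, and $T\to\Spec(A)$ is an isomorphism over the dense open subset $U$ where the $h_j$ do not all vanish. If $y\in T$ lies over $s\in\Spec(A)$, the dimension inequality \cite[Proposition 5.6.5]{EGA} reads
$$\dim(\cO_{T,y})+\mathrm{trdeg}(\kappa(y)/\kappa(s))\leq\dim(A_s)\leq n.$$
This proves the first assertion. It also proves the second, as the generic fiber is a point and $\dim(\cO_{T,y})\geq 1$ at all other points $y$. The inverse image $T_0\subset T$ of $\Spec(A)\setminus U$ has dimension $\leq n-1$. The first projection maps $W$ to $T_0$, with fibers of dimension $\leq n-1$. Hence $\dim(W)\leq 2n-2$.
\end{proof}

\begin{thm}
\label{thmain}
Let $A$ be a Noetherian compact domain of dimension $\leq n$, with $n\geq 1$. Then $p(\Frac(A))\leq 5n+q(A)$.
\end{thm}

\begin{proof}
Up to a square factor, a nonzero sum of squares in $\Frac(A)$ is of the form $h_0^2+\dots+h_m^2$ with $h_j\in A$. Let $T$ and $W$ be as in Lemma \ref{lemdim}. If $x\in X(A)$ and $y\in T_x(\C)$, then $\bar y\in T_x(\C)$, so $(y,\bar y)$ is a complex point of $T\times_AT$. It lies in $W$ when $y$ is not real. The schemes $Z:=T$ and $W$ therefore show that $Y_A(h)$ is $n$-small, and Proposition \ref{propsmall} applies.
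\end{proof}

\section{Fields of analytic origin}

It remains to estimate $q(A)$ for the rings we are interested in. This yields Theorem \ref{th2} in \S\ref{parlocal}, Theorem \ref{th3} in \S\ref{parStein} and Theorem \ref{th1} in \S\ref{parM}.

\subsection{Henselian local rings}
\label{parlocal}

\begin{thm}
\label{thlocal}
Let $(A,\km)$ be a Henselian Noetherian local domain of dimension $n\geq 1$, with fraction field $F$ and residue field $k$.
\begin{enumerate}[(i)]
\item If $k$ is a number field, then $p(F)\leq 5n+4$.
\item If $k$ is real closed, then $p(F)\leq 5n+2$.
\end{enumerate}
\end{thm}

\begin{proof}
In both cases $A$ is a $\Q$-algebra. By Hensel's lemma, a unit of $A$ whose residue lies in $\Sigma_N(k)$ is a sum of $N$ squares in $A$.

(i) If $a\in\km$, then $1+Ca$ is a square for all $C\in\Q$, so all morphisms $A\to\R$ vanish on $a$. Hence $X(A)=X(k)$ is finite. By Siegel's theorem \cite{Siegel}, the totally positive elements of $k$ are sums of $4$ squares. If $X(k)$ is empty, then $-1\in\Sigma_4(F)$ and $p(F)\leq 5$. If not, an element that is positive on $X(A)$ is a unit with totally positive residue. So $q(A)\leq 4$, and we apply Theorem \ref{thmain}.

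(ii) As $k$ may be nonarchimedean, we work with a subring of $A$. Let $O\subset k$ be the valuation ring of elements bounded by an integer. Its residue field $k_0$ is archimedean, and we view it as a subfield of $\R$. Let $A'\subset A$ be the inverse image of $O$. It contains $\km$, so $\Frac(A')=F$. Let $x:A'\to k_0\subset\R$ be the natural morphism. Any $a\in A'$ with $x(a)>0$ is a square in $A'$. Applying this to $C\pm a$ for $C\in\Q$ shows that $X(A')=\{x\}$. So $A'$ is a compact domain and $q(A')=2$.

By Proposition \ref{propsmall}, it suffices to show that $Y_{A'}(h)$ is $n$-small for all nonzero $h\in(A')^{m+1}$. Let $I\subset A[y_0,\dots,y_m]$ be the ideal generated by the homogeneous polynomials vanishing at $h$, and let $\bar I$ be its image in $k[y]$. By Lemma \ref{lemdim}, the scheme $\Proj(k[y]/\bar I)$ has dimension $\leq n-1$. Let $J$ be the image of $\bar I\cap O[y]$ in $k_0[y]$. The graded pieces of $O[y]/(\bar I\cap O[y])$ are finitely generated torsion-free modules over a valuation ring, and hence are free. So $k_0[y]/J$ and $k[y]/\bar I$ have the same Hilbert function, and $Z:=\Proj(k_0[y]/J)$ has dimension $\leq n-1$.

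Every homogeneous element of $J$ lifts to $I\cap A'[y]$. It follows that $Y_{A'}(h)$ consists of complex points of the $k_0$-scheme $Z$. As $k_0\subset\R$, so does its conjugate. We may thus take $W$ to be the complement of the diagonal in $Z\times_{k_0}Z$.
\end{proof}

\subsection{Stein compacta}
\label{parStein}

We let $G$ act on $\C^m$ by complex conjugation. The symmetrization used in the next proof is taken from the proof of \cite[Lemma 2.3]{Vanishing}.

\begin{lem}
\label{lememb}
Let $U$ be a reduced $G$-equivariant Stein space of dimension $\leq n$. There exists a proper injective $G$-equivariant holomorphic map $\Psi:U\to\C^{4n+2}$. For such a map, $\Psi^{-1}(\R^{4n+2})=U^G$.
\end{lem}

\begin{proof}
By Narasimhan's theorem \cite{Narasimhan}, there is a proper injective holomorphic map $\iota:U\to\C^{2n+1}$. Set $\iota':=\overline{\iota\circ\sigma}$ and $\Psi:=(\iota+\iota',i(\iota-\iota'))$. The last assertion follows from injectivity and equivariance.
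\end{proof}

\begin{lem}
\label{lempoly}
Let $L\subset\C^m$ be a $G$-invariant polynomially convex compact set such that the first coordinate $z_1$ is positive on $L\cap\R^m$. There exists $P\in\R[z_1,\dots,z_m]$ that is a sum of $2m$ squares in $\R(z_1,\dots,z_m)$, and such that $\mathrm{Re}(z_1-P)>0$ on $L$.
\end{lem}

\begin{proof}
Choose $\delta>0$ with $z_1>\delta$ on $L\cap\R^m$, and $R\geq 1$ with $|z_j|<R$ on $L$ for all $j$. Set $Q:=[-2R,2R]^m$ and $Q':=Q\cap\{z_1\leq\delta\}$, so $L\cap Q'=\varnothing$. Set $C:=8(R+\delta)$.

The union of a $G$-invariant polynomially convex compact set and of a compact subset of $\R^m$ is polynomially convex (\cite[Theorem 2]{SC}, see also \cite[Lemma~2.3]{Vanishing}). The Oka--Weil theorem applied to $L\cup Q'$ therefore gives a polynomial $E$ with $C|E|^2<\delta/3$ on $L$ and $|E-1|<1/2$ on $Q'$. Since both sets are $G$-invariant, we may replace the coefficients of $E$ with their real parts. The real polynomial $P_0:=z_1-\delta+CE^2$ is then positive on $Q'$ and on $Q\setminus Q'$. Define
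$$\Pi_d:=\prod_{j=1}^m\big(1+(z_j/R)^{2d}\big)\quad\textrm{and}\quad P:=P_0+\frac{\delta}{4}\,\Pi_d.$$
For $d$ large enough, one has $\deg(P_0)\leq 2d$, as well as $|\Pi_d|<4/3$ on $L$ and $|P_0|\leq\frac{\delta}{8}\Pi_d$ on $\R^m\setminus Q$. Fix such a $d$. Then $|z_1-P-\delta|<2\delta/3$ on $L$, so $\mathrm{Re}(z_1-P)>0$ there.

The polynomial $P$ is positive on $Q$, and $P\geq\frac{\delta}{8}\Pi_d$ on $\R^m\setminus Q$. The element $P/\prod_j(1+z_j^2)^d$ of $\R\langle z_1,\dots,z_m\rangle$ is thus bounded below by a positive constant on $\R^m$, and hence on $\PP^1(\R)^m$. We conclude by Corollary \ref{cortorus} and Lemma \ref{lemprod} (i).
\end{proof}

\begin{prop}
\label{propStein}
Let $S$ be a normal $G$-equivariant Stein space of dimension $n\geq 1$. Let $K\subset S$ be a $G$-invariant Stein compact subset with $K/G$ connected. If $g\in\cO(K)^G$ is positive on $K^G$, then $g\in\Sigma_{8n+7}(\cM(K)^G)$.
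\end{prop}

\begin{proof}
Choose a $G$-invariant Stein open neighborhood $U$ of $K$ such that $g$ is defined on $U$ and positive on $U^G$. Let $\Psi$ be as in Lemma \ref{lememb}. Set $m:=4n+3$, and consider the proper map $\Phi:=(g,\Psi):U\to\C^m$. Its image is a closed analytic subset of $\C^m$ by Remmert's theorem, and hence is the zero locus of a family of entire functions. It therefore contains the polynomial hull $L$ of $\Phi(K)$. The real points of $\Phi(U)$ come from $U^G$, so $z_1$ is positive on $L\cap\R^m$.

Let $P$ be given by Lemma \ref{lempoly}. By Lemma \ref{lemspec} (ii), the function $P\circ\Phi$ is a sum of $2m=8n+6$ squares in $\cM(K)^G$. The difference $g-P\circ\Phi$ has positive real part near $K$, so its principal square root belongs to $\cO(K)^G$.
\end{proof}

\begin{thm}
\label{thStein}
Let $S$ and $K$ be as in Proposition \ref{propStein}. Then $p(\cM(K)^G)\leq 13n+8$. If $K\subset S^G$, then $p(\cM(K)^G)\leq 5n+2$.
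\end{thm}

\begin{proof}
We first reduce to the case where $K$ is semianalytic. Up to a square factor, a sum of squares in $\cM(K)^G$ is a sum of squares in $\cO(U)^G$, for some $G$-invariant Stein open neighborhood $U$ of $K$. Let $\Psi$ be as in Lemma \ref{lememb}. Let $D$ be a closed ball centered at the origin and containing $\Psi(K)$, taken in $\R^{4n+2}$ if $K\subset S^G$ and in $\C^{4n+2}$ otherwise. As $D$ is convex and $\Psi$ is proper, the $G$-invariant semianalytic compact set $\Psi^{-1}(D)$ is Stein. So is the union $K'$ of those of its finitely many connected components that meet $K$. The quotient $K'/G$ is connected, and $K'\subset S^G$ if $K\subset S^G$. Since $\cM(K')^G$ is a subfield of $\cM(K)^G$, we may replace $K$ with $K'$.

By Frisch's theorem \cite[Th\'eor\`eme (I,9)]{Frisch}, the ring of holomorphic germs along a semianalytic Stein compact set is Noetherian. By Cartan's Theorem B, the maximal ideals of $\cO(K)$ correspond to the points of $K$, and its completed local rings at these ideals are those of $S$. So $\cO(K)$ has dimension $\leq n$. Set $A:=\cO(K)^G$. As $\cO(K)=A\otimes_\R\C$, the domain $A$ is also Noetherian of dimension $\leq n$.

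A ring morphism $A\to\R$ is automatically $\R$-linear. Its complexification is evaluation at a point of $K$, and this point is fixed by $G$ because $\cO(K)$ separates points. Hence $X(A)=K^G$ is compact. Proposition \ref{propStein} shows that $q(A)\leq 8n+8$. If $K\subset S^G$, the functions that are positive on $K$ are squares, and $q(A)=2$. Both bounds now follow from Theorem \ref{thmain}.
\end{proof}

\subsection{Compact real-analytic manifolds}
\label{parM}

\begin{cor}
\label{corM}
Let $M$ be a connected compact real-analytic manifold of dimension $n\geq 1$. Then $p(\cM(M))\leq 5n+2$, and every nonnegative real-analytic function on $M$ is a sum of $5n+2$ squares in $\cM(M)$.
\end{cor}

\begin{proof}
By Grauert's theorem \cite{Grauert}, one has $M=S^G$ for some $G$-equivariant Stein manifold $S$ of dimension $n$, in which $M$ has a basis of Stein neighborhoods. The $G$-equivariant holomorphic germs along $M$ are the real-analytic functions on $M$. Theorem \ref{thStein} gives the first assertion. The second follows from it and from the theorem of Ruiz and Jaworski recalled in \S\ref{parcompact}.
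\end{proof}

The following well-known consequence of Cassels' theorem shows that a linear bound is the best one can hope for.

\begin{prop}
\label{proplower}
One has $p(\R((x_1,\dots,x_n)))\geq n$, and $p(\cM(M))\geq n$ for every connected compact real-analytic manifold $M$ of dimension $n$.
\end{prop}

\begin{proof}
Suppose that $v^2(x_1^2+\dots+x_n^2)=w_1^2+\dots+w_{n-1}^2$ in $\R[[x_1,\dots,x_n]]$, with $v\neq 0$. The terms of lowest degree in a sum of real squares cannot cancel. Extracting them, we would express $x_1^2+\dots+x_n^2$ as a sum of $n-1$ squares in $\R(x_1,\dots,x_n)$, which is impossible by \cite{Cassels}. For the second assertion, choose real-analytic functions $x_1,\dots,x_n$ on $M$ that form a system of coordinates centered at some point. Taylor expansion then embeds $\cM(M)$ in $\R((x_1,\dots,x_n))$.
\end{proof}

\begin{rems}
(i) When $K^G$ is empty, Proposition \ref{propStein} applies to $g=-1$. The level of the field $\cM(K)^G$ is then at most $8n+7$.

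(ii) Our arguments do not apply to noncompact manifolds. Compactness is used to choose $\nu$ in Theorem \ref{thcircle} and the $H_j$ in Proposition \ref{propsmall}. Their degrees in the variables $t_j$ are not controlled, and could grow along an exhaustion by compact subsets.
\end{rems}

\end{document}
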